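\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[POLYNOMIAL BOUNDS FOR SMOOTH MODELS]{ON POLYNOMIAL BOUNDS FOR RESOLUTIONS OF SINGULARITIES AND CANONICAL RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex projective variety of dimension $n$ and degree $d$ has a log resolution of degree at most $d^{C(n)}$. The resolution is allowed to modify the smooth locus. It follows that a variety of general type, or a Jacobian elliptic variety of Kodaira dimension $n-1$, has a smooth model of degree polynomial in its volume. It also follows that the canonical ring of a variety of general type is generated in degrees polynomial in the volume.
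\end{abstract}

\maketitle

\section{Introduction}
Pluricanonical maps turn numerical information about a variety into projective geometry. By the theorem of Hacon and M$^{\rm c}$Kernan \cite{hm06}, Takayama \cite{tak06} and Tsuji \cite{tsu06}, there is an integer $r_n$ for which $|r_nK_X|$ is birational on every smooth projective $n$-fold of general type. The analogue for the Iitaka fibration was proved by Jiang \cite{jia13} when $\kappa(X)=n-1$. Birkar and Zhang \cite{bz16} proved it with a constant depending on the index of the fiber and on a Betti number of a smooth model of its canonical cover, and proofs of the general case have recently appeared \cite{oai26,hls26}.

These theorems give a projective model whose degree is linear in the volume. But this model may be very singular, while the invariants one wants to control live on a resolution. Hironaka's theorem and Noetherian induction show that the resolutions are bounded, without saying how large they are.

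\begin{question}\label{question}
Fix $n$. Does every projective variety of dimension $n$ and degree $d$ have a smooth projective model of degree bounded by a polynomial in $d$?
\end{question}

Our main result answers Question \ref{question} affirmatively in every dimension. Throughout, $C$ denotes a constant depending only on $n$.

\begin{theorem}\label{main thm}
Let $X\subset\PP^N$ be an $n$-dimensional projective variety of degree at most $d$, where $d\geq2$. Let $\mathfrak a\subset\OO_X$ be a non-zero ideal generated by forms of degree at most $d$. Then there are a birational morphism $\pi:Y\to X$ from a smooth projective variety, a reduced simple normal crossings divisor $D$ and a very ample divisor $A$ on $Y$ such that
\begin{enumerate}
\item $\pi|_{Y\setminus D}$ is an open immersion, and $\mathfrak a\OO_Y$ is the ideal of a divisor supported on $D$;
\item $\OO_Y(A)\otimes\pi^*\OO_X(-1)$ is very ample;
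\item $A^n\leq d^{C}$ and $D\cdot A^{n-1}\leq d^{C}$.
\end{enumerate}
In particular, the sum of the Betti numbers of $Y$ is at most $d^{C}$.
\end{theorem}

\begin{theorem}\label{model thm}
Let $v\geq2$ and let $X$ be a smooth projective $n$-fold. Assume that either
\begin{enumerate}
\item $X$ is of general type and $\vol(K_X)\leq v$, or
\item $\kappa(X)=n-1\geq1$, the Iitaka fibration has a rational section, and the Iitaka volume of $X$ is at most $v$.
\end{enumerate}
Then $X$ is birational to a smooth subvariety of $\PP^{2n+1}$ of degree at most $v^{C}$.
\end{theorem}

\begin{theorem}\label{ring thm}
Let $X$ be a smooth projective $n$-fold of general type with $\vol(K_X)\leq v$, where $v\geq2$. Then the canonical ring $\bigoplus_{m\geq0}H^0(X,mK_X)$ is generated in degrees at most $v^{C}$. The Cartier index of the canonical divisor at each point of the canonical model is also at most $v^{C}$.
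\end{theorem}

Question \ref{question} is classical for curves. In arbitrary dimension, the bounds known to us are those of Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{bgmw11}. They concern the stronger, functorial form of resolution, and lie in a level of the Grzegorczyk hierarchy which grows with $n$. Binyamini and Novikov \cite{bn19} obtain polynomial bounds for coverings by analytic charts, which do not give a birational model. Theorem \ref{main thm} is a resolution in the weak sense of Abramovich and de Jong \cite{adj97} and of Bogomolov and Pantev \cite{bp96}: the map $\pi$ need not be an isomorphism over the smooth locus. Theorem \ref{ring thm} is a quantitative form of the finite generation theorem \cite{bchm10}. Some bound in terms of $n$ and $v$ follows from boundedness; the new point is that it is polynomial.

The proof of Theorem \ref{main thm} runs as follows. As in Jung's method, we project $X$ to $\PP^n$ and reduce to resolving a hypersurface $\{g=0\}$. Following \cite{dj96,adj97}, we fiber $\PP^n$ in lines and resolve the discriminant by induction. We then pass to the splitting field of $g$, form the family of stable pointed rational curves, and divide by the Galois group.

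There are two difficulties. The splitting field may have degree $d!$, and the quotient is in general not toroidal. We remove both by marking the roots of \emph{all derivatives} of $g$ along the lines. This device comes from Thom's lemma and the $p$-adic cell decompositions of Cohen \cite{coh69} and Denef \cite{den86}. Semi-roots play a similar part in the local theory of quasi-ordinary singularities \cite{gon03}. With the extra markings the quotient is toroidal (Section 5). Its log canonical divisor is then Cartier and relatively ample, and it yields a polarization whose degree is computed on $\PP^n$, without reference to the splitting field.

It remains to resolve a toroidal pair while keeping a small ample divisor. We do this in a logarithmic number of steps, each of which costs a constant factor (Sections 3 and 4). Theorem \ref{model thm} follows from Theorem \ref{main thm} and the uniform pluricanonical maps. For Theorem \ref{ring thm}, the smooth model bounds the local indices of the canonical model, and these bound the degrees of the generators (Section 6).

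\section{Preliminaries}
\subsection{Notation and conventions}
The ground field is $\CC$, varieties are irreducible, and germs are taken in the analytic topology. The value of $C=C(n)$ may increase from line to line. Parameters such as $d,k,v$ are always at least $2$, so constant factors can be absorbed into the exponent. The \textbf{Iitaka volume} of a smooth projective variety of Kodaira dimension $\kappa\geq1$ is $\limsup_m \kappa!\,h^0(mK_X)/m^{\kappa}$. We refer to \cite{laz04} for positivity and vanishing theorems.

\begin{lemma}\label{kt}
Let $A$ and $H$ be nef Cartier divisors on a projective $n$-fold, with $H^n\geq1$. Then $A^i\cdot H^{n-i}\leq(A\cdot H^{n-1})^i$ for $1\leq i\leq n$.
\end{lemma}
\begin{proof}
The sequence $A^i\cdot H^{n-i}$ is log concave \cite[\S1.6]{laz04}.
\end{proof}

\subsection{Toroidal pairs}
A pair $(Y,D)$, with $Y$ normal and $D$ a reduced divisor, is \textbf{toroidal} if each of its germs is isomorphic to a germ of a toric variety with its toric boundary. Then $K_Y+D$ is Cartier. For $y\in Y$, let $M_y$ be the group of germs of Cartier divisors supported on $D$, and let $N_y$ be the dual lattice. The orders of vanishing along the branches of $D$ are the primitive generators of a cone $\sigma_y\subset N_y\otimes\mathbb R$. The intersection of these branches is the \textbf{stratum} at $y$.

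A unit on $Y\setminus D$ defines an element of each $M_y$. A set of units \textbf{separates} $(Y,D)$ if it spans $M_y\otimes\QQ$ for every $y$. In that case distinct branches at a point belong to distinct components of $D$, since they give different orders to some unit. So $(Y,D)$ has no self-intersection, and the cones $\sigma_y$ form a finite conical complex $\Sigma$. We use the following facts from \cite[Chapter II]{kkms73}.
\begin{enumerate}
\item[(T1)] A rational subdivision $\Sigma'$ of $\Sigma$ gives a toroidal pair $(Y',D')$ and a proper birational morphism $\pi:Y'\to Y$, which is an isomorphism over $Y\setminus D$. We have $D'=\pi^{-1}(D)$ and $K_{Y'}+D'=\pi^*(K_Y+D)$. If $\Sigma'$ is unimodular, then $(Y',D')$ is \textbf{log smooth}: $Y'$ is smooth and $D'$ has simple normal crossings.
\item[(T2)] Let $\Sigma'$ be unimodular. Let $\varphi$ be integral and linear on the cones of $\Sigma'$, and strictly concave on each cone of $\Sigma$ with respect to $\Sigma'$. Let $E$ be the divisor whose coefficients are the values of $\varphi$ at the primitive generators. Then $-E$ is $\pi$-ample.
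\item[(T3)] The normalized blow-up of a fractional ideal, locally generated by functions whose divisors are supported on $D$, is given by a subdivision.
\end{enumerate}
Units which separate $(Y,D)$ also separate $(Y',D')$.

\begin{lemma}[Abhyankar]\label{abhyankar}
Let $(W,\Delta)$ be log smooth. Let $V\to W$ be a finite surjective morphism from a normal variety, \'etale over $W\setminus\Delta$, and let $\Delta_V$ be the reduced preimage of $\Delta$. Then $(V,\Delta_V)$ is toroidal. Each germ of $V$ is the quotient of a polydisc by a finite diagonal group, and has the same cone as the germ below it, with a sublattice of finite index. The stratum of the germ maps isomorphically to the stratum below it.
\end{lemma}
\begin{proof}
Locally, $W\setminus\Delta$ has fundamental group $\ZZ^k$. So every connected finite cover is dominated by one which extracts roots of the equations of $\Delta$.
\end{proof}

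\begin{lemma}[cf.\ \cite{adj97}]\label{quotient}
Let a finite group $\Gamma$ act on a toroidal germ $(Y,D,y)$. Assume that it preserves each branch of $D$ and acts trivially on the stratum. Then the quotient germ, with the image of $D$, is toroidal. It has the same cone, with a finer lattice.
\end{lemma}
\begin{proof}
Choose local equations $m_1,\dots,m_k$ for a basis of $M_y$. The value at $y$ of the unit $\gamma^*m_i/m_i$ is a character $\chi_i(\gamma)$. The average of $\chi_i(\gamma)^{-1}\gamma^*m_i$ over $\Gamma$ is a unit times $m_i$, so we may assume that $\gamma^*m_i=\chi_i(\gamma)m_i$. By averaging we also find invariant functions which restrict to coordinates on the stratum. These functions and the monomials in the $m_i$ identify the germ with that of a toric variety times an affine space. In this chart $\Gamma$ acts through the torus of the first factor.
\end{proof}

\subsection{Stable pointed rational curves}
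For $b\geq2$, let $\overline M_{0,b+1}$ be the fine moduli space of stable rational curves with $b+1$ markings. The cross ratios embed it in a product of projective lines \cite{ghp88}. On the universal curve, let $\psi$ be the relative canonical divisor plus the sum of the marked sections. It is relatively ample by stability, and it is base point free \cite{kap93}. The following is a special case of log purity \cite{moc99}.

\begin{lemma}\label{purity}
In the situation of Lemma \ref{abhyankar}, every morphism $V\setminus\Delta_V\to M_{0,b+1}$ extends to a morphism $V\to\overline M_{0,b+1}$.
\end{lemma}
\begin{proof}
It suffices to extend each cross ratio $\lambda$, and we may work on a polydisc covering a germ of $V$. Both $\lambda$ and $1-\lambda$ are units off the boundary. Write $\lambda=um_1/m_2$, where $u$ is a unit and $m_1,m_2$ are coprime monomials. If neither monomial is $1$, then $m_2-um_1$ vanishes at the origin and is not divisible by any coordinate. So it has a zero off the boundary, which is impossible. Hence $\lambda$ or $1/\lambda$ is holomorphic.
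\end{proof}

\section{Unimodular subdivisions}
Let $\Sigma$ be a finite conical complex of dimension at most $n$. We say that it has \textbf{size} at most $k$ if, for each cone $\sigma$ with lattice $N_\sigma$, some injective homomorphism $N_\sigma\to\ZZ^{\dim\sigma}$ sends the primitive generators into $[-k,k]^{\dim\sigma}$.

A single simplicial cone has a unimodular triangulation by vectors of polynomial length \cite{vth}. We need a version for complexes which also bounds a support function.

\begin{proposition}\label{subdivision}
Assume that $\Sigma$ has size at most $k$. Then there are a unimodular subdivision $\Sigma'$ and a function $\varphi$ as in {\rm(T2)} whose values at the primitive generators lie in $[0,k^{C}]$.
\end{proposition}

A \textbf{marked subdivision} is a simplicial subdivision of $\Sigma$ with a non-zero lattice point chosen on each ray. The \textbf{multiplicity} of a cone is the index, in the lattice of its span, of the subgroup generated by its markings. A function linear on the cones is determined by its values at the markings. Such a function $\varphi$ is \textbf{$\delta$-concave} if it remains concave on each cone of $\Sigma$ whenever these values are changed by at most $\delta$.

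Put $c=1/(5n)$. A \textbf{move} on a marked subdivision is the following operation. Choose non-zero cones $\tau$, no two of which lie in a common cone. In each of them choose a lattice point
$$w_\tau=\sum\lambda_iu_i,\qquad c\leq\lambda_i\leq1,$$
where the $u_i$ are the markings of $\tau$. Perform the star subdivisions at the $w_\tau$, and use the $w_\tau$ as markings. If $\tau$ is a ray, only its marking changes. A cone of multiplicity $\mu$ containing $\tau$ is replaced by cones of multiplicities $\lambda_i\mu$.

\begin{lemma}\label{move}
Let $\varphi$ be $\delta$-concave, with values in $[0,R]$ at the markings, where $0<\delta\leq1\leq R$. After a move there is a $\delta'$-concave function with values in $[0,(n+1)R]$ at the markings, where $\delta'=c\delta/(8n+8)$.
\end{lemma}
\begin{proof}
Let $\chi_\tau$ be linear on the new cones, equal to $1$ at $w_\tau$ and to $0$ at the other markings. Let $x_i$ be the analogous function for $u_i$ on the old cones. On any cone $\sigma$ of $\Sigma$ containing $\tau$ we have
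\begin{equation}\label{hat}
\chi_\tau=\min_i x_i/\lambda_i.
\end{equation}
Set $\varphi'=\varphi+\frac{c\delta}{8}\sum_\tau\chi_\tau$. Its values at the markings lie in $[0,nR+1]$.

A perturbation by at most $\delta'$ has the form $\theta+\sum s_\tau\chi_\tau$, where $\theta$ is linear on the old cones, $|\theta|\leq\delta'$ at the old markings, and $|s_\tau|\leq(n+1)\delta'$. So we must show that
$$\varphi+\theta+\sum_\tau t_\tau\chi_\tau,\qquad 0\leq t_\tau\leq c\delta/4,$$
is concave on $\sigma$. This can be checked near a general point of each wall. Such a point has a neighborhood in $\sigma$ covered by at most two old cones, so at most two of the $\chi_\tau$ are non-zero there. By (\ref{hat}), our function is locally a minimum of perturbations of $\varphi$ by at most $\delta'+\delta/2\leq\delta$. Each of these is concave.
\end{proof}

A non-zero cone with markings $u_i$ is \textbf{good} if it contains a lattice point $\sum\lambda_iu_i$ with $c\leq\lambda_i\leq1-c$ for all $i$.

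\begin{lemma}\label{good}
Every cone of multiplicity $\mu>1$ has a good face.
\end{lemma}
\begin{proof}
The lattice points $\sum\lambda_iu_i$ with $0\leq\lambda_i<1$ represent a group of order $\mu$, and each $\lambda_i$ is a homomorphism from this group to $\mathbb R/\ZZ$. For each $i$, the proportion of elements with $\lambda_i\in(0,c)\cup(1-c,1)$ is therefore at most $2c$. Since $2nc+1/\mu<1$, some non-zero element has all $\lambda_i$ in $\{0\}\cup[c,1-c]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subdivision}]
Let $b_\tau$ be the sum of the primitive generators of a cone $\tau$ of $\Sigma$. We start from the barycentric subdivision with markings $b_\tau$. A cone $\sigma$ has at most $(2k+1)^n$ rays. So, in the coordinates of $\sigma$, all minors formed from the $b_\tau$ with $\tau\subset\sigma$ are bounded in absolute value by
$$\Lambda=n!\,\bigl(k(2k+1)^n\bigr)^n.$$
In particular all multiplicities are at most $\Lambda$.

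Put $\varepsilon=1/((2n+2)\Lambda)$ and $\varphi_0(b_\tau)=\varepsilon^{n-\dim\tau}$. We claim that $\varphi_0$ is $\varepsilon^{n+1}$-concave. An interior wall of $\sigma$ separates two complete flags of faces $\tau_1\subset\tau_2\subset\dots\subset\sigma$ which differ in one place, say $\tau_j\neq\tau_j'$. Modulo the span of $\tau_{j-1}$, the vector $b_{\tau_{j+1}}$ is a positive combination of $b_{\tau_j}$ and $b_{\tau'_j}$. By Cramer's rule there is a relation
$$\beta b_{\tau_{j+1}}+\sum_{i<j}\beta_ib_{\tau_i}-\alpha b_{\tau_j}-\alpha'b_{\tau'_j}=0$$
with integer coefficients of absolute value at most $\Lambda$, and with $\alpha,\alpha',\beta>0$. A function is concave across the wall if and only if the same combination of its values is non-negative. For $\varphi_0$ this combination is at least $\varepsilon^{n-j-1}(1-n\Lambda\varepsilon)\geq\varepsilon^n/2$. A perturbation by $\varepsilon^{n+1}$ changes it by at most $(n+1)\Lambda\varepsilon^{n+1}=\varepsilon^n/2$. This proves the claim.

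We now proceed in rounds. At the start of a round the rays are colored by $\{1,\dots,n\}$ so that the rays of each cone have distinct colors. For a barycentric subdivision, color each barycenter by the dimension of its cone. A cone of the starting complex is called intact as long as none of its faces, itself included, has been used in a move of the round.

For each non-empty set $S$ of colors in turn, make one move, using all intact good cones with color set $S$ and points with $\lambda_i\leq1-c$. This is allowed, because a starting cone has at most one face with color set $S$. By Lemma \ref{good}, no cone of multiplicity greater than $1$ stays intact. Hence the multiplicity of each such cone drops by a factor of at most $1-c$ on every piece. We end the round with a barycentric subdivision, marking each barycenter by the sum of the markings of its cone. Performed in decreasing order of dimension, this takes at most $n-1$ moves with all $\lambda_i=1$. It restores the coloring and does not increase the multiplicities.

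After $O(\log\Lambda)$ rounds all multiplicities are $1$, so the subdivision is unimodular and the markings are primitive. Each round has at most $2^n+n$ moves, so we have made at most $C\log k$ moves. By Lemma \ref{move} there is a $\delta$-concave function $\varphi_1$, with $\delta\geq k^{-C}$ and with values in $[0,k^C]$ at the markings. Let $\varphi$ take the values $\lceil2\varphi_1/\delta\rceil$ at the markings. It is integral and $1$-concave, hence strictly concave.
\end{proof}

\section{Resolving toroidal models}
\begin{definition}\label{model}
Let $q\in\CC[t_1,\dots,t_n]$ be non-zero, and let $U=\{q\neq0\}\subset\mathbb A^n\subset\PP^n$. A \textbf{toroidal model} over $U$ is a normal projective variety $Y$ with a surjective morphism $\nu:Y\to\PP^n$ such that
\begin{enumerate}
\item $\nu$ is finite and \'etale over $U$;
\item with $D=Y\setminus\nu^{-1}(U)$, the pair $(Y,D)$ is toroidal and is separated by the units of $U$.
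\end{enumerate}
Let $H$ be the pullback of a hyperplane. The model has \textbf{complexity} at most $k$ if $\deg q\leq k$, $H^n\leq k$, and $A\cdot H^{n-1}\leq k$ for some ample Cartier divisor $A$.
\end{definition}

The Hurwitz formula on the preimage of a general line gives
\begin{equation}\label{hurwitz}
(K_Y+D)\cdot H^{n-1}\leq H^n\deg q.
\end{equation}

\begin{proposition}\label{resolve}
A toroidal model over $U$ of complexity at most $k$ has a subdivision which is a log smooth toroidal model over $U$ of complexity at most $k^{C}$.
\end{proposition}
\begin{proof}
We first bound the size of the conical complex. The units of $U$ are generated by the constants and the irreducible factors $p$ of $q$. The divisor of $p$ on $Y$ is a difference of two members of $|(\deg p)H|$. Each component $D_j$ of $D$ has $D_j\cdot A^{n-1}\geq1$, so Lemma \ref{kt} gives
$$|\mathrm{ord}_{D_j}(p)|\leq(\deg p)\,H\cdot A^{n-1}\leq k^n.$$
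These factors separate $(Y,D)$. For each cone $\sigma$, some $\dim\sigma$ of them therefore embed $N_\sigma$ in $\ZZ^{\dim\sigma}$. So the size is at most $k^n$.

Proposition \ref{subdivision} and (T2) give a projective morphism $\pi:Y'\to Y$ with $(Y',D')$ log smooth. They also give an integral divisor $E$ such that $-E$ is $\pi$-ample and $0\leq E\leq RD'$, for a positive integer $R\leq k^C$. Put
$$L=K_{Y'}+D'-\tfrac1RE.$$
The pair $(Y',D'-\frac1RE)$ is lc, and $L$ is $\pi$-ample by (T1). By the Cone Theorem \cite[Theorem 1.1]{fuj11}, every $L$-negative extremal ray is spanned by a curve of $L$-degree at least $-2n$. Such a curve is not contracted by $\pi$, so its $\pi^*A$-degree is at least $1$. Hence $L+2n\pi^*A$ is nef. As $L+m\pi^*A$ is ample for $m\gg0$, so is $L+(2n+1)\pi^*A$.

Thus $A'=R(L+(2n+1)\pi^*A)$ is an ample Cartier divisor. By (\ref{hurwitz}),
$$A'\cdot H^{n-1}\leq R\bigl(k^2+(2n+1)k\bigr)\leq k^C.\qedhere$$
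\end{proof}

\section{Creating toroidal models}
\begin{proposition}\label{create}
Let $g\in\CC[t_1,\dots,t_n]$ be non-zero, of degree at most $d$. Then there are an open set $U=\{q\neq0\}\subset\{g\neq0\}$ and a log smooth toroidal model $\nu:Y\to\PP^n$ over $U$, of complexity at most $d^{C}$, such that $\nu$ is birational.
\end{proposition}

\begin{proof}
For $n=1$ take $Y=\PP^1$ and $q=t_1g$. Let $n\geq2$, and assume the statement in dimension $n-1$.

We may assume that $g$ has degree $e\geq1$ and, after a linear change of coordinates, that it is monic of degree $e$ in $t=t_n$. Let $G$ be the squarefree part of
$$t(t-1)\prod_{j=0}^{e-1}\frac{\partial^jg}{\partial t^j},$$
normalized to be monic in $t$. Its degree $b$ in $t$ equals its total degree, and $2\leq b\leq d^2+2$. Its discriminant $h\in\CC[t_1,\dots,t_{n-1}]$ is non-zero, of degree at most $b^2$.

Apply the induction hypothesis to $t_1\cdots t_{n-1}h$. We get an open set $U_W=\{q_W\neq0\}$ and a log smooth model $(W,\Delta)$ over it, with an ample divisor $A_W$. Both $\deg q_W$ and $A_W\cdot H_W^{n-2}$ are at most $d^C$. Put $q=q_WG$ and $U=\{q\neq0\}$.

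Let $V$ be the normalization of $W$ in the splitting field of $G$, and let $\Gamma$ be the Galois group. Over $U_W$ the cover is \'etale, and the roots $a_1,\dots,a_b$ of $G$ take distinct values at every point. So Lemmas \ref{abhyankar} and \ref{purity} apply, and $(\PP^1;a_1,\dots,a_b,\infty)$ extends to a family of stable curves $\cC\to V$. The group $\Gamma$ acts on $\cC$. It fixes the function $t$ and the marking $\infty$, and permutes the other markings.

Let $D_\cC$ be the union of the marked sections and the preimage of $\Delta_V$. Near a smooth point of a fiber, $\cC$ is the product of a germ of $V$ and a disc. Near a node it is given by $xy=\rho$, where the divisor of $\rho$ is supported on $\Delta_V$. Hence $(\cC,D_\cC)$ is toroidal, and
\begin{equation}\label{psi}
K_\cC+D_\cC\sim\psi+(\text{pullback of }K_W+\Delta).
\end{equation}
The action on $\cC\setminus D_\cC$ is free, with quotient $U$. Let $Y_1=\cC/\Gamma$, let $D_1=Y_1\setminus U$, and let $f:Y_1\to W$ be the induced morphism.

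The derivatives of $g$ enter through the next lemma. A special point of a fiber is a node or a marked point.

\begin{lemma}\label{two points}
Let $P$ be a component of the fiber of $\cC$ over $v\in V$. If $\gamma\in\Gamma$ fixes $v$ and preserves $P$, then it fixes two distinct special points of $P$.
\end{lemma}
\begin{proof}
For each marking $i$, let $p_i\in P$ be the special point which equals that marking or leads to it. Clearly $\gamma$ fixes $p_\infty$, and it preserves the set $I=\{i: p_i\neq p_\infty\}$. It is enough to find $i\in I$ fixed by $\gamma$. If $a_i$ is $0$ or $1$ for some $i\in I$, we are done. Otherwise, let $j$ be the largest integer such that $F=\partial^jg/\partial t^j$ has a root $a_i$ with $i\in I$. We show that $F$ has exactly one such root. As $F$ is $\Gamma$-invariant, this root is then fixed by $\gamma$.

By stability there are $i_0,i_1\in I$ with $p_{i_0}\neq p_{i_1}$. Put
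$$s=\frac{t-a_{i_0}}{a_{i_1}-a_{i_0}},\qquad s_i=\frac{a_i-a_{i_0}}{a_{i_1}-a_{i_0}}.$$
The function $s$ is the morphism $\cC\to\PP^1$ which forgets all markings except $i_0,i_1,\infty$. It maps $P$ isomorphically and contracts the other components of that fiber. So $s_i\in\OO_{V,v}$ for $i\in I$, and $1/s_i\in\mathfrak m_v$ for $i\notin I$.

Let $e_i\geq0$ be the multiplicity of $a_i$ as a root of $F$. Up to a factor in $\CC(V)^*$, the polynomial $F$ equals
$$\Phi(s)=\prod_{i\in I}(s-s_i)^{e_i}\prod_{i\notin I}(1-s/s_i)^{e_i}\in\OO_{V,v}[s].$$
The reduction of $\Phi$ modulo $\mathfrak m_v$ has degree $l=\sum_{i\in I}e_i\geq1$. So the reduction of $d\Phi/ds$ is non-zero, of degree $l-1$. Form $\Phi_1$ from $\partial F/\partial t$ in the same way. By the choice of $j$, its reduction is $1$. The polynomials $d\Phi/ds$ and $\Phi_1$ are proportional over $\CC(V)$, and each has a coefficient which is a unit. So their ratio is a unit of $\OO_{V,v}$, and $l=1$.
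\end{proof}

\begin{lemma}\label{toroidal}
The pair $(Y_1,D_1)$ is toroidal and is separated by the units of $U$.
\end{lemma}
\begin{proof}
Let $z\in\cC$ lie over $v\in V$. We check the hypotheses of Lemma \ref{quotient} for the stabilizer $\Gamma_z$. By Lemma \ref{abhyankar}, it preserves each branch of $\Delta_V$ at $v$ and acts trivially on the stratum $T$ at $v$.

If $z$ is a marked point, the branches of $D_\cC$ are the section and the preimages of the branches of $\Delta_V$. The stratum at $z$ maps isomorphically to $T$. So the hypotheses hold.

If $z$ is a node, the stratum again maps isomorphically to $T$. Over a branch of $\Delta_V$ there is either one branch of $D_\cC$, or there are two, which correspond to the two sides of the node. Only one side leads to $\infty$, so $\Gamma_z$ does not exchange them.

Otherwise $z$ is a non-special point of a component $P$. The branches of $D_\cC$ come from $V$, and the stratum is the product of $T$ and a disc. By Lemma \ref{two points}, each element of $\Gamma_z$ fixes three points of $P$, so it acts trivially on $P$. It also acts trivially on $T$ and has finite order. Hence it acts trivially on the tangent space of the stratum, and so on the stratum.

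Thus $(Y_1,D_1)$ is toroidal, with the same cones as $(\cC,D_\cC)$, and separation can be checked on $\cC$. The units of $U_W$ span $M_v\otimes\QQ$. If $z$ is not special, then $M_z=M_v$. If $z$ is special, then $M_z/M_v\cong\ZZ$. The class of a unit $u$ in this group is the residue at $z$, along one branch of the fiber, of the relative logarithmic form $du/u$. For $u=G$ the residue is $1$ at each finite marking and $-b$ at $\infty$. By the residue theorem, the residue at a node is, up to sign, the number of markings which that node separates from $\infty$. None of these numbers is zero.
\end{proof}

By Lemma \ref{toroidal}, the divisor
$$A_1=K_{Y_1}+D_1-f^*(K_W+\Delta)+f^*A_W$$
is Cartier. By (\ref{psi}), its pullback to $\cC$ is the sum of $\psi$ and the pullback of $A_W$. This sum is ample, since $\psi$ is nef and relatively ample. So $A_1$ is ample.

Let $Y_2$ be the normalized graph of $(1:t_1:\dots:t_n):Y_1\dashrightarrow\PP^n$. The $t_i$ are units on $U$, so $Y_2$ is a toroidal model over $U$ by (T3). The Cartier divisor $A_2=A_1+H$ is ample on $Y_2$, where we omit pullbacks from the notation.

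We compute its degree on a general line of $\PP^n$. This line projects isomorphically onto a general line of $\PP^{n-1}$. The form $\bigwedge_{i<n}dt_i/t_i$ is a non-zero section of $K_W+\Delta$, so the degree of $f^*(K_W+\Delta)$ is non-negative. With (\ref{hurwitz}) we get
$$A_2\cdot H^{n-1}\leq\deg q+A_W\cdot H_W^{n-2}+1\leq d^C.$$
Therefore $Y_2$ has complexity at most $d^C$, and Proposition \ref{resolve} gives the required $Y$.
\end{proof}

\section{Generators of the canonical ring}
In this section $Z$ is the canonical model of an $n$-fold of general type, $K=K_Z$, and $R=\bigoplus_{m\geq0}H^0(Z,mK)$. The global Cartier index of $K$ can be much larger than its local indices, so we need a bound in terms of the latter. We combine the cutting of lc centers \cite{as95,kaw97} with Koll\'ar's non-vanishing argument \cite{kol93}, using a linear recurrence in place of the Hilbert polynomial.

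\begin{proposition}\label{generators}
If the Cartier index of $K$ at every point of $Z$ is at most $r$, then $R$ is generated in degrees at most $Cr^2$.
\end{proposition}

\begin{lemma}\label{recurrence}
Under this hypothesis, the Hilbert quasi-polynomial of a finitely generated graded $R$-module is either zero or does not vanish at $(n+1)r^2$ consecutive integers.
\end{lemma}
\begin{proof}
Let $\zeta$ be a root of unity of order greater than $r$. For each $x\in Z$, every large multiple $m$ of the index at $x$ gives a member of $|mK|$ missing $x$, and we can choose $m$ with $\zeta^m\neq1$. So some ideal of finite colength in $R$ has homogeneous generators of degrees $d_i$ with $\zeta^{d_i}\neq1$. Their Koszul homology on the module has finite length. Hence $\prod(1-z^{d_i})$ times the Hilbert series is a Laurent polynomial, and the series has no pole at $\zeta$.

The quasi-polynomial is therefore a combination of the functions $m^j\zeta^m$, with $j\leq n$ and $\zeta$ of order at most $r$. It satisfies a linear recurrence of order at most $(n+1)r^2$ with non-zero constant term, and the assertion follows.
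\end{proof}

\begin{lemma}\label{cut}
Keep the same hypothesis. Let $\Theta\sim_\QQ tK$ be effective, with $(Z,\Theta)$ lc but not klt at $x$. Let $S$ be the minimal lc center through $x$. Then for some positive $m\leq t+3+(n+1)r^2$ there is a member of $|mK|$ whose support does not contain $S$.
\end{lemma}
\begin{proof}
By the usual tie-breaking (see \cite{kaw97}), there are a log resolution $\mu:\widetilde Z\to Z$, an ample $\QQ$-divisor $L$ and a $\QQ$-divisor $B$ such that
$$K_{\widetilde Z}+B+L\sim_\QQ(1+t')\mu^*K,\qquad t'<t+1,\qquad\mu_*B\geq0.$$
Here the union of $B$ and the exceptional divisors has simple normal crossings support. One component $F$ of $B$ has coefficient $1$ and image $S$. All other components whose images contain $x$ have coefficients less than $1$.

Fix a Weil divisor representing $K$ and a sufficiently small rational $\varepsilon>0$. Put
$$N_m=\lceil m\mu^*K-B\rceil,\qquad N'_m=\lceil m\mu^*K-B+\varepsilon F\rceil.$$
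Then $N'_m=N_m+F$ if the coefficient of $F$ in $m\mu^*K$ is an integer, and $N'_m=N_m$ otherwise. The sums $J=\bigoplus_{m\geq0} H^0(N_m)$ and $J'=\bigoplus_{m\geq0} H^0(N'_m)$ are homogeneous ideals of $R$, with $J\subset J'$. A section in $J'_m\setminus J_m$ defines a member of $|mK|$ whose pullback does not contain $F$. So the support of this member does not contain $S$.

The function $\chi(N'_m)-\chi(N_m)$ is a quasi-polynomial in $m$. By Kawamata--Viehweg vanishing, it equals $\dim(J'/J)_m$ for all $m\geq t+2$. It is non-zero for large divisible $m$: near $x$ the sheaf $\mu_*\OO(N'_m)$ is then $\OO_Z(mK)$, while the sections of $\mu_*\OO(N_m)$ vanish on $S$. Now apply Lemma \ref{recurrence} to $J'/J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generators}]
Fix $x\in Z$. We first find $m\leq Cr^2$ and a member of $|mK|$ missing $x$. Start with $\Theta=0$, $S=Z$ and a member $G$ of $|r_nK|$.

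Suppose that $(Z,\Theta)$ is lc at $x$ with minimal center $S$, and that $G\in|mK|$ does not contain $S$. If $x\notin G$ we stop. Otherwise add $\lambda G$ to $\Theta$, where $\lambda\in(0,1]$ is the log canonical threshold at $x$. The new minimal center lies in $S\cap G$ by \cite[Proposition 1.5]{kaw97}, so its dimension is smaller. Lemma \ref{cut} then gives a new $G$. The process stops after at most $n$ steps. If $\Theta\sim_\QQ tK$, then $t\leq r_n$ after the first step, and each later step replaces $t$ by at most $2t+3+(n+1)r^2$. So the final $m$ is at most an integer $m_0\leq Cr^2$ independent of $x$.

Choose a homogeneous basis of $R_1\oplus\dots\oplus R_{m_0}$, with degrees $d_i$. It generates the unit ideal in the sheaf of algebras $\bigoplus_{m\in\ZZ}\OO_Z(mK)$. The part of degree $m$ of its Koszul complex,
$$\cdots\to\bigoplus_{i<j}\OO_Z((m-d_i-d_j)K)\to\bigoplus_i\OO_Z((m-d_i)K)\to\OO_Z(mK)\to0,$$
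is therefore exact. By Kawamata--Viehweg vanishing, $H^j(Z,lK)=0$ for $j>0$ and $l\geq2$. So the last map is surjective on global sections when $m\geq(n+1)m_0+2$.
\end{proof}

\section{Proof of \ref{main thm}, \ref{model thm} and \ref{ring thm}}
\begin{proof}[Proof of Theorem \ref{main thm}]
A general linear projection $X\to\PP^n$ is finite, of degree at most $d$. It factors through a finite birational map onto a hypersurface in $\PP^{n+1}$. Outside the discriminant, which has degree at most $d^2$, this hypersurface is \'etale over $\PP^n$, and hence isomorphic to $X$.

The sheaf $\mathfrak a(d)$ is generated by linearly independent sections $s_1,\dots,s_l$ of $\OO_X(d)$, and $l\leq h^0(\OO_X(d))\leq d^{n+1}+n$. The norm of each $s_i$ is a non-zero form of degree at most $d^2$ on $\PP^n$. Let $g$ be the dehomogenized product of these norms and the discriminant. Then $\deg g\leq d^C$. Proposition \ref{create} gives $U=\{q\neq0\}$ and a log smooth model $Y_0\to\PP^n$, with an ample divisor $A_0$ such that $A_0\cdot H^{n-1}\leq d^C$.

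Let $X_1$ be the normalization of $Y_0$ in $\CC(X)$. Since $X$ is finite over $\PP^n$, there is a birational morphism $X_1\to X$, and it is an isomorphism over $U$. By Lemma \ref{abhyankar}, $X_1$ is a toroidal model over $U$. The divisors of the $s_i$ are supported on its boundary. By (T3), the normalized blow-up $X_2$ of $\mathfrak a\OO_{X_1}$ is again a toroidal model. Write $\mathfrak a\OO_{X_2}=\OO(-F)$. Then $A_0+dH-F$ is ample, as it is the pullback of an ample divisor under the finite map $X_2\to Y_0\times\PP^{l-1}$. Since $F\geq0$, the model $X_2$ has complexity at most $d^C$.

Let $(Y,D)$ be the log smooth model given by Proposition \ref{resolve}, and let $A'$ be its ample divisor. Then (1) holds. By \cite{dem96}, $2K_Y+mA'$ is very ample for an integer $m$ depending only on $n$. So $A=2K_Y+mA'+H$ is very ample and satisfies (2). By (\ref{hurwitz}) we have $A\cdot H^{n-1}\leq d^C$. Lemma \ref{kt} now bounds $A^n$ and $H\cdot A^{n-1}$ by $d^C$. As $D$ is contained in a member of $|(\deg q+1)H|$, we get (3).

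Finally, a general projection embeds $Y$ in $\PP^{2n+1}$ with degree $A^n$. There it is cut out by forms of degree at most $A^n$, and Milnor's bound \cite{mil64} gives the assertion on Betti numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model thm}]
By Theorem \ref{main thm} and a general projection, it suffices to find a possibly singular model of degree at most $Cv$. In case (1) the image of $|r_nK_X|$ has degree at most $r_n^nv$.

In case (2), by \cite{jia13} there is an integer $m$, depending only on $n$, such that $|mK_X|$ defines the Iitaka fibration. Choose a smooth projective model $T$ of the base which maps to the image of this system, and let $H$ be the pullback of a hyperplane. Then $X$ is birational to a minimal Weierstrass model
$$y^2=x^3+ax+b,\qquad a\in H^0(T,4L),\quad b\in H^0(T,6L),$$
for some divisor $L$. We may assume that the discriminant has simple normal crossings support and that the $j$-invariant is a morphism. This model has canonical singularities \cite{nak88}. So, with $P=K_T+L$, we have $H^0(X,kK_X)=H^0(T,kP)$ for all $k\geq0$. In particular $\vol(P)\leq v$, and $mP-H$ has a non-zero section.

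By Kodaira's formula, $L\sim_\QQ M+B$ with $M$ nef and $(T,B)$ klt. By vanishing, $h^0(P+kH)$ and $h^0(K_T+kH)$ are given for $k\geq1$ by polynomials of degree $n-1$. Each is non-zero for some $k\leq n$, and hence for $k=n$. Choose non-zero sections $u$ of $P+nH$ and $\theta$ of $K_T+nH$. If we trivialize $L$ by $u/\theta$, the coefficients of the equation become
$$a\theta^4u^2/u^6\qquad\text{and}\qquad b\theta^6/u^6.$$
These are ratios of sections of $6(P+nH)$.

Put $m'=6(1+nm)+m$. The system $|m'P|$ maps $T$ birationally onto a variety $T'$ of degree at most $(m')^{n-1}v$. On $T'$ the two coefficients are ratios of linear forms with a common denominator. So $X$ is birational to a component of a divisor of bidegree $(1,3)$ in $T'\times\PP^2$. Its degree in the Segre embedding is at most $Cv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring thm}]
By Theorem \ref{model thm} we may assume that $X$ has a very ample divisor $A$ with $\delta=A^n\leq v^C$. Adjunction on a curve section gives $K_X\cdot A^{n-1}\leq\delta^2$. So every effective $G\sim_\QQ K_X$ has multiplicity at most $\delta^2$ at every point, and $(X,tG)$ is klt for $0\leq t<\delta^{-2}$.

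Let $Z$ be the canonical model. Every effective $G_Z\sim_\QQ K_Z$ is the transform of such a $G$. On a common resolution, the pullback of $K_X+tG$ is at least the pullback of $K_Z+tG_Z$. Hence $(Z,tG_Z)$ is klt, and the $\alpha$-invariant of $K_Z$ is at least $\delta^{-2}$.

By \cite[Theorems A and D]{bj20}, the normalized volume of every closed point $x\in Z$ satisfies
$$\widehat{\vol}(x,Z)\geq(1+1/n)^{-n}\,\alpha(K_Z)^n\vol(K_Z).$$
Since $\vol(K_Z)\geq r_n^{-n}$, this is at least $v^{-C}$. By \cite[Corollary 1.4]{xz21}, the Cartier index of $K_Z$ at $x$ is at most $n^n/\widehat{\vol}(x,Z)\leq v^C$. Proposition \ref{generators} finishes the proof.
\end{proof}

\begin{remark}
The section in Theorem \ref{model thm}(2) cannot be omitted. Dolgachev surfaces with multiple fibers of orders $2$ and $2k+1$ have the distinct Iitaka volumes $\frac12-\frac1{2k+1}$, so they are not birationally bounded. We have not tried to optimize the exponents. We do not know whether the polynomial bound in Theorem \ref{main thm} survives if $\pi$ is required to be an isomorphism over the smooth points outside the zero set of $\mathfrak a$.
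\end{remark}

\end{document}
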